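\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage[breaklinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\CL}{\mathcal C}
\newcommand{\CC}{\mathbb C}
\newcommand{\td}{\mathrm{td}}
\newcommand{\pw}{\mathrm{pw}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\FO}{\mathrm{FO}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cone}{cone}
\renewcommand{\phi}{\varphi}

\begin{document}
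\title{A Classification of Lov\'asz-Type Theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Lov\'asz-type theorem characterises equivalence in each fragment of a logic by homomorphism counts from a class of finite structures. Dawar, Jakl and Reggio (2021) gave a method for deriving such theorems from game comonads, and proposed using it to find more of them. We determine all logics that are closed under interpretations and admit a Lov\'asz-type theorem, up to mutual refinement of their fragments. Under first-order interpretations there are exactly four non-trivial ones, corresponding to tree-depth, path-width, tree-width and isomorphism. Under quantifier-free interpretations there is, in addition, one strictly increasing sequence of weaker logics, given by the nesting depth of quantifiers that count tuples. No assumption is made on the classes from which homomorphisms are counted. As a consequence we obtain a Lindstr\"om-type theorem: finite-variable counting logic is the strongest such logic in which no single fragment decides isomorphism. This limits every attempt to extend the known theorems to vectorised generalised quantifiers, with or without comonads. The classification follows from a more general result, which describes the homomorphism counts determined by any logic closed under interpretations and products.
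\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

A finite relational structure $A$ is determined up to isomorphism by the numbers $\hom(F,A)$ of homomorphisms into it from all finite structures $F$. This theorem of Lov\'asz~\cite{Lovasz} has three well-known counterparts in finite model theory. The counts from structures of bounded tree-width capture counting logic with a bounded number of variables~\cite{Dvorak,DGR}. The counts from structures of bounded tree-depth capture counting logic of bounded quantifier depth~\cite{Grohe20}. In between, bounded path-width captures finite-variable counting logic with restricted conjunctions~\cite{MS,Schindling}.

Dawar, Jakl and Reggio~\cite{DJR} showed that the theorems for tree-width and tree-depth are instances of one categorical result, applied to the game comonads of~\cite{ADW,AS}. They suggested that further comonads would lead to further Lov\'asz-type theorems. There is no shortage of candidates. Counting logic has many extensions by generalised quantifiers, and graph theory has many width measures. This raises the question of which logics have a Lov\'asz-type theorem and, in particular, whether any of them lies between counting logic and isomorphism.

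We answer this question for logics closed under interpretations. We view a logic as a family of equivalence relations, one for each of its fragments, and we identify two logics if every fragment of either is refined by a fragment of the other. Closure under interpretations means that whatever one fragment can say about a structure defined on tuples of elements of $A$, another fragment can say about $A$. This is the usual requirement that a logic be closed under logical reductions, and we need it only for quantifier-free definitions. Our main result (Theorem~\ref{t:main}) is that the logics with this property and a Lov\'asz-type theorem are exactly the following. They are listed in strictly increasing order, and the second row contains one logic for each $d\geq 1$.

\begin{center}
\renewcommand{\arraystretch}{1.2}
\small
\begin{tabular}{lll}
 & \emph{Counts from structures of} & \emph{Fragments} \\ \hline
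$\HH_0$ & size zero & trivial \\
$\HH_d$ & bounded width at height $d$ & $d$ nested tuple-counting quantifiers \\
$\HH_{\td}$ & bounded tree-depth & counting, bounded quantifier depth \\
$\HH_{\pw}$ & bounded path-width & counting, restricted conjunction \\
$\HH_{\tw}$ & bounded tree-width & counting, boundedly many variables \\
$\HH_{\infty}$ & any shape & isomorphism
\end{tabular}
\end{center}

The logics in the second row are the only ones that are not closed under all first-order interpretations. So, for logics closed under first-order reductions, the four known theorems are the only non-trivial ones. In particular, such a logic cannot go beyond the Weisfeiler--Leman hierarchy and retain a Lov\'asz-type theorem, unless one fixed fragment already determines every graph up to isomorphism.

The classification is derived from a result that does not presuppose a Lov\'asz-type theorem (Theorem~\ref{t:general}). If a logic is closed under interpretations and products, then the classes whose homomorphism counts are determined by one of its fragments are precisely those in one row of the table. The proof rests on an identity (Lemma~\ref{l:transfer}): if a structure $C$ can be decomposed into small pieces along a structure $F$, then $\hom(C,A)$ is a linear combination of counts from $F$ into structures built from $A$ by two fixed interpretations and a product. Excluded-minor theorems then tell us which structures decompose along which.

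We prove the general result in Section~\ref{s:general}. In Section~\ref{s:list} we show that every entry of the table occurs and that no two coincide; this includes a Lov\'asz-type theorem for tuple-counting quantifiers. Section~\ref{s:applications} contains applications to Lindstr\"om-type theorems, generalised quantifiers and game comonads. In Section~\ref{s:graphs} we show that no further cases arise for logics defined only on simple graphs.

\subsection*{Related work}
The closest earlier result is due to Seppelt~\cite{Seppelt}. He proved that if equivalence in a logic closed under graph complementation is characterised by homomorphism counts, then the class of graphs can be taken to be minor-closed, and he used this to bring graph minor theory to bear on logics. His theorem leaves every minor-closed class as a candidate. Lichter, Pago and Seppelt~\cite{LPS} ruled out a Lov\'asz-type theorem for one particular extension of counting logic, namely linear-algebraic logic. They also treat counting modulo primes, which we do not. Individual homomorphism indistinguishability relations are characterised in algebraic and topological terms in~\cite{DMRSSZ}, and comonads for very general classes of structures are constructed in~\cite{AJP}.

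The chain of width measures in the table is the one found by Blumensath and Courcelle~\cite{BC} in a different setting, that of monadic second-order transductions between classes of incidence structures. The combinatorial lemmas in Section~\ref{s:decompositions} follow their work. Lemma~\ref{l:transfer} combines the encoding of one structure along a minor of another, as in~\cite{Grohe07}, with an inclusion-exclusion argument of the kind used in~\cite{DJ}. What is new here is the classification of logics and its consequences.

\section{Preliminaries on Logics and Width Measures}\label{s:prelim}

\subsection{Structures and interpretations}
Signatures are finite and relational, with positive arities. Structures are finite and may be empty. We write $\hom(F,A)$ for the \emph{number} of homomorphisms $F\to A$. For a class $\F$ of $\sigma$-structures, $A\equiv_{\F}B$ means that $\hom(F,A)=\hom(F,B)$ for all $F\in\F$. We write $A+B$ for the disjoint union, $A\times B$ for the categorical product, and $A[U]$ for the substructure induced on $U$. Recall that
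\begin{align*}
\hom(F,A\times B)&=\hom(F,A)\hom(F,B),\\
\hom(F+F',A)&=\hom(F,A)\hom(F',A),
\end{align*}
and that $\hom(F,A+B)=\hom(F,A)+\hom(F,B)$ when $F$ is connected.

The \emph{Gaifman graph} $G_F$ is the simple graph on the universe of $F$ in which distinct elements are adjacent if they occur together in a tuple of some relation. Components and width measures of a structure are those of its Gaifman graph. Connected graphs are non-empty. We regard simple graphs as structures with one symmetric irreflexive relation.

An \emph{interpretation} $\Theta$ from $\sigma$ to $\tau$ of \emph{dimension} $m\geq 1$ consists of a quantifier-free $\sigma$-formula $\delta(\bar x)$ and, for each $R\in\tau$ of arity $r$, a quantifier-free $\sigma$-formula $\phi_R(\bar x_1,\dots,\bar x_r)$. Here all tuples of variables have length $m$, and equality is allowed. The $\tau$-structure $\Theta(A)$ has universe $\{\bar a\in A^m\mid A\models\delta(\bar a)\}$, and its relations are defined on this set by the formulas $\phi_R$. When quantifiers are allowed, we explicitly say \emph{first-order interpretation}.

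\subsection{Logics}
A Lov\'asz-type theorem concerns only the equivalence relations that the fragments of a logic induce. We therefore take these as primitive.

\begin{definition}\label{d:logic}
A \emph{logic} $\LL$ assigns to each signature $\sigma$ a non-empty set $\LL[\sigma]$ of equivalence relations on $\sigma$-structures, each implied by isomorphism. We call them the \emph{fragments} of $\LL$. We write $\LL\leq\LL'$ if every fragment of $\LL$ is implied by some fragment of $\LL'$, and call $\LL$ and $\LL'$ \emph{equivalent} if $\LL\leq\LL'\leq\LL$.

A logic \emph{has a Lov\'asz-type theorem} if it is equivalent to a logic all of whose fragments have the form $\equiv_{\F}$. It \emph{counts} a class $\F$ if one of its fragments implies $\equiv_{\F}$.
\end{definition}

For example, let $\CL$ be first-order logic with the counting quantifiers $\exists_{\geq i}$. Its $k$-variable fragments $\CL^k$ form one logic in this sense, and its fragments $\CL_n$ of quantifier depth $n$ form another. We consider two closure conditions.
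\begin{enumerate}
\item[(I)] For every interpretation $\Theta$ from $\sigma$ to $\tau$ and every ${\approx}\in\LL[\tau]$, there is ${\approx'}\in\LL[\sigma]$ such that $A\approx'B$ implies $\Theta(A)\approx\Theta(B)$.
\item[(P)] For every ${\approx}\in\LL[\sigma]$, there is ${\approx'}\in\LL[\sigma]$ such that $A\approx'B$ implies $A\times T\approx B\times T$ for all $\sigma$-structures $T$.
\end{enumerate}
Both conditions are invariant under equivalence of logics. A logic with a Lov\'asz-type theorem always satisfies (P), because $\hom(F,-)$ is multiplicative. So do many others, such as first-order logic graded by quantifier depth. We say that $\LL$ is \emph{closed under first-order interpretations} if (I) holds for all of these.

\subsection{Width measures}
For $k\geq 1$ and $d\geq 0$, define classes $\D_{d,k}$ of simple graphs as follows. The class $\D_{0,k}$ contains only the empty graph. A graph belongs to $\D_{d+1,k}$ if each of its components $C$ has a set $S$ of at most $k$ vertices such that $C-S\in\D_{d,k}$. Thus $\D_{1,k}$ consists of the graphs whose components have at most $k$ vertices, and $\D_{d,1}$ consists of the graphs of tree-depth at most $d$. We use the same notation for the class of all structures, in a given signature, whose Gaifman graphs lie in $\D_{d,k}$.

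Let $\Lambda$ be the well-ordered set
\[
0<1<2<\dots<\td<\pw<\tw<\infty .
\]
For an integer $d$, a class of $\sigma$-structures is \emph{$d$-bounded} if it is contained in $\D_{d,k}$ for some $k$. It is \emph{$\td$-bounded}, \emph{$\pw$-bounded} or \emph{$\tw$-bounded} if it has bounded tree-depth, path-width or tree-width, respectively. Every class is \emph{$\infty$-bounded}. These conditions become weaker along $\Lambda$; note that $\D_{d,k}\subseteq\D_{dk,1}$. The \emph{rank} $\rk\F$ is the least $\lambda\in\Lambda$ such that $\F$ is $\lambda$-bounded. A class is $\td$-bounded precisely when its rank is an integer.

The \emph{blow-up} $G\boxtimes K_m$ of a graph $G$ replaces each vertex by an $m$-clique and each edge by all edges between the two cliques.

\begin{lemma}\label{l:robust}
If a class of graphs is $\lambda$-bounded and $m\geq 1$, then so is the class of all minors of the graphs $G\boxtimes K_m$ with $G$ in the class.
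\end{lemma}
\begin{proof}
This is standard for tree-depth, path-width and tree-width. If $G\in\D_{d,k}$, then $G\boxtimes K_m\in\D_{d,km}$ by induction on $d$. Closure of $\D_{d,k}$ under minors also follows by induction. Indeed, let $M$ be a connected minor of a connected graph $C$, let $S\subseteq V(C)$, and let $S'$ consist of the vertices of $M$ whose branch sets meet $S$. Then $|S'|\leq|S|$, and $M-S'$ is a minor of $C-S$.
\end{proof}

For $\lambda\in\Lambda$, define the logic $\HH_\lambda$ by
\[
\HH_\lambda[\sigma]\coloneqq\{{\equiv_{\F}}\mid \F\text{ is a $\lambda$-bounded class of $\sigma$-structures}\}.
\]
By~\cite[Theorems~18 and~21]{DJR}, $\HH_{\td}$ is equivalent to $(\CL_n)_n$ and $\HH_{\tw}$ is equivalent to $(\CL^k)_k$. By Lov\'asz's theorem, $\HH_\infty$ is equivalent to the logic whose only fragment is isomorphism.

\section{A General Classification Theorem}\label{s:general}

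We can now state our main result.

\begin{theorem}\label{t:main}
\leavevmode
\begin{enumerate}
\item\label{i:complete} Every logic that satisfies \textup{(I)} and has a Lov\'asz-type theorem is equivalent to $\HH_\lambda$ for some $\lambda\in\Lambda$.
\item\label{i:sound} Every $\HH_\lambda$ satisfies \textup{(I)}, and $\HH_\lambda\leq\HH_\mu$ if, and only if, $\lambda\leq\mu$.
\item\label{i:fo} $\HH_\lambda$ is closed under first-order interpretations if, and only if, $\lambda$ is one of $0$, $\td$, $\pw$, $\tw$ and $\infty$.
\end{enumerate}
\end{theorem}

Items~\ref{i:sound} and~\ref{i:fo} are proved in Section~\ref{s:list}. In this section we deduce item~\ref{i:complete} from the following more general statement.

\begin{theorem}\label{t:general}
Let $\LL$ be a logic satisfying \textup{(I)} and \textup{(P)}. Then there is $\lambda\in\Lambda$ such that, in every signature, $\LL$ counts exactly the $\lambda$-bounded classes.
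\end{theorem}

In other words, each such logic has a greatest sublogic with a Lov\'asz-type theorem, and this sublogic is one of the $\HH_\lambda$.

\subsection{Decomposing one structure along another}\label{s:decompositions}
We use the generalisation of tree decompositions to arbitrary index graphs, cf.~\cite{DK}.

\begin{definition}
Let $G$ be a simple graph and $C$ a structure. A \emph{$k$-decomposition of $C$ along $G$} assigns to each vertex $v$ of $G$ a \emph{bag} $\beta(v)\subseteq C$ of at most $k$ elements, so that
\begin{enumerate}[label=(\roman*)]
\item the entries of each tuple in a relation of $C$ lie in a common bag;
\item for each $x\in C$, the set $\{v\mid x\in\beta(v)\}$ is non-empty and connected in $G$.
\end{enumerate}
\end{definition}

A $k$-decomposition along a minor of $G$ yields one along $G$: give every vertex of a branch set the corresponding bag, and give all other vertices the empty bag. Also, a tree decomposition of $G_C$ is a decomposition of $C$ along the tree, since every clique of a graph is contained in a bag of any tree decomposition.

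Let $Y_{d,m}$ be the complete $m$-ary rooted tree whose leaves are at distance $d$ from the root. The next lemma is a form of the excluded tree theorem of~\cite{BC}. We include a proof for our definitions.

\begin{lemma}\label{l:excluded-tree}
Let $m\geq 2$ and $d\geq 0$. If a graph $G$ has no path with more than $\ell$ vertices and no $Y_{d,m}$ minor, then $G\in\D_{d,m^\ell}$.
\end{lemma}
\begin{proof}
We may assume that $G$ is connected. Fix a depth-first search tree of $G$. Its branches have at most $\ell$ vertices, and every edge of $G$ joins a vertex to one of its ancestors. Let $G_v$ be the subgraph induced by $v$ and its descendants.

Define $s(v)\coloneqq 0$ if $v$ is a leaf. Otherwise, let $t$ be the maximum of $s$ over the children of $v$. Put $s(v)\coloneqq t+1$ if at least $m$ children attain this maximum, and $s(v)\coloneqq t$ if not. By induction from the leaves, $G_v$ has a $Y_{s(v),m}$ minor in which $v$ belongs to the branch set of the root. Hence $s(v)<d$ for all $v$.

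It remains to show that $G_v\in\D_{s(v)+1,m^\ell}$, again by induction from the leaves. Let $S$ be the set of vertices $w$ of $G_v$ with $s(w)=s(v)$. As $s$ does not increase away from the root, $S$ is a subtree containing $v$. Each of its vertices has fewer than $m$ children in $S$, so $|S|\leq m^\ell$. The components of $G_v-S$ are graphs $G_w$ with $s(w)<s(v)$, and these belong to $\D_{s(v),m^\ell}$.
\end{proof}

\begin{lemma}\label{l:decompose}
Let $\K$ be a class of $\sigma$-structures and $\F$ a class of $\tau$-structures with $\rk\K\leq\rk\F$. Then there is $k\geq 1$ such that every component of a member of $\K$ has a $k$-decomposition along $G_F$ for some $F\in\F$. If $\rk\F=\infty$, then $k$ can be chosen to depend only on $\sigma$.
\end{lemma}
\begin{proof}
We distinguish cases according to $\rk\F$. If it is $0$, the members of $\K$ have no components.

Suppose that $\rk\F=d+1$. Then $\F$ has bounded tree-depth, so the paths in its Gaifman graphs have bounded length. As $\F$ is not $d$-bounded, Lemma~\ref{l:excluded-tree} shows that every $Y_{d,m}$ is a minor of one of these graphs. Choose $j$ with $\K\subseteq\D_{d+1,j}$. It suffices to show that every connected graph $C\in\D_{d+1,j}$ has a $(d+1)j$-decomposition along $Y_{d,m}$ for all large $m$. For $d=0$, take a single bag. For $d>0$, choose $S$ with $|S|\leq j$ and $C-S\in\D_{d,j}$. By induction, decompose the components of $C-S$ along distinct subtrees below the root, and then add $S$ to the bag of every vertex of $Y_{d,m}$.

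If $\rk\F=\pw$, then $\F$ has unbounded tree-depth. Considering depth-first search trees, we see that its Gaifman graphs contain arbitrarily long paths. Since $\K$ has bounded path-width, the claim follows.

If $\rk\F=\tw$, then $\F$ has unbounded path-width, so every tree is a minor of one of its Gaifman graphs~\cite{RS1}. Since $\K$ has bounded tree-width, the claim follows.

If $\rk\F=\infty$, then $\F$ has unbounded tree-width, so every grid is a minor of one of its Gaifman graphs~\cite{RS5}. Given a non-empty $\sigma$-structure $C$, take a grid with one row for each element $x$ and one column for each tuple $t$ in a relation of $C$. If there are no such tuples, use one column with the empty tuple. Let the bag at $(x,t)$ consist of $x$ and the entries of $t$. The vertices whose bags contain a given element form the union of one row and some columns, which is connected. The bags have size at most one more than the maximum arity in $\sigma$.
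\end{proof}

\subsection{Transferring homomorphism counts}\label{s:transfer}
We now turn decompositions into identities between homomorphism counts. It is essential that the interpretations involved do not depend on the decomposition. All information about the decomposition will be stored in the second factor of a product.

Fix signatures $\sigma,\tau$ and an integer $k\geq 1$. Let $\rho$ be the signature with
\begin{itemize}
\item a unary symbol $P_\alpha$ for each atomic $\sigma$-formula $\alpha$ with variables among $x_1,\dots,x_k$, including the equalities;
\item a binary symbol $N_{ij}$ for all $1\leq i,j\leq k$, and one more binary symbol $N$.
\end{itemize}
Note that $\rho$ depends only on $\sigma$ and $k$.

Let $\Theta$ be the following $k$-dimensional interpretation from $\sigma$ to $\rho$. The universe of $\Theta(A)$ is $A^k$, the relation $N$ holds of all pairs, and
\[
P_\alpha^{\Theta(A)}\coloneqq\{\bar a\mid A\not\models\alpha(\bar a)\},
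\qquad
N_{ij}^{\Theta(A)}\coloneqq\{(\bar a,\bar a')\mid a_i\neq a'_j\}.
\]
Let $\Pi$ be the following one-dimensional interpretation from $\rho$ to $\tau$. The universe of $\Pi(X)$ consists of the elements of $X$ that lie in no $P_\alpha$. Call two such elements \emph{compatible} if no binary relation of $X$ holds between them in either direction. Each $R\in\tau$ is interpreted as the set of all tuples, of the right length, whose distinct entries are pairwise compatible.

The idea is that $\Theta(A)$ records which constraints are violated, while a $\rho$-structure $T$ records which constraints are imposed. Then $\Pi(\Theta(A)\times T)$ keeps what violates no imposed constraint.

\begin{lemma}\label{l:transfer}
Let $F$ be a $\tau$-structure, and let $C$ be a $\sigma$-structure that has a $k$-decomposition along $G_F$ with no empty bags. Then there is a $\rho$-structure $T$ on the universe of $F$ such that, for every $\sigma$-structure $A$,
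\begin{equation}\label{eq:transfer}
|\Aut(G_F)|\cdot\hom(C,A)=\sum_{U\subseteq F}(-1)^{|F\setminus U|}\hom\bigl(F,\Pi(\Theta(A)\times T[U])\bigr).
\end{equation}
\end{lemma}
\begin{proof}
List each bag $\beta(v)$ as a $k$-tuple $\bar c^{\,v}$, with repetitions if necessary. Define $T$ by
\begin{align*}
P_\alpha^T&\coloneqq\{v\mid C\models\alpha(\bar c^{\,v})\},\\
N_{ij}^T&\coloneqq\{(v,w)\mid c^v_i=c^w_j\},\\
N^T&\coloneqq\{(v,w)\mid v,w\text{ are distinct and non-adjacent in }G_F\},
\end{align*}
and put $W\coloneqq\Pi(\Theta(A)\times T)$.

A pair $(\bar a,v)$ belongs to $W$ precisely when $\bar a$ satisfies every atomic formula that $\bar c^{\,v}$ satisfies. This says that $c^v_i\mapsto a_i$ is a well-defined homomorphism $f\colon C[\beta(v)]\to A$. We may therefore write the elements of $W$ as pairs $(f,v)$. Two elements $(f,v)$ and $(f',w)$ are compatible precisely when $v$ and $w$ are equal or adjacent, and $f$ and $f'$ agree on $\beta(v)\cap\beta(w)$. Moreover, a function $g\colon F\to W$ is a homomorphism precisely when it sends adjacent elements to equal or compatible ones.

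The structure $\Pi(\Theta(A)\times T[U])$ is the substructure of $W$ induced by the pairs $(f,v)$ with $v\in U$. By inclusion-exclusion, the right-hand side of~\eqref{eq:transfer} is therefore the number of homomorphisms $g\colon F\to W$ whose second coordinate $\pi\colon F\to F$ is surjective. Such a $\pi$ is a bijection that sends edges of the finite graph $G_F$ to edges, so it is an automorphism of $G_F$.

Fix $\pi\in\Aut(G_F)$. The functions $g\colon F\to W$ with second coordinate $\pi$ have the form $g(u)=(f_{\pi(u)},\pi(u))$, for a unique family of homomorphisms $f_v\colon C[\beta(v)]\to A$ indexed by $v\in F$. Since $\pi$ permutes the edges of $G_F$, the function $g$ is a homomorphism if, and only if, $f_v$ and $f_w$ agree on $\beta(v)\cap\beta(w)$ for every edge $vw$. By condition~(ii), such a family consists of the restrictions of a unique function $C\to A$. By condition~(i), this function is a homomorphism. Conversely, every homomorphism $C\to A$ gives such a family. Thus each automorphism contributes exactly $\hom(C,A)$.
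\end{proof}

\begin{proposition}\label{p:transfer}
Let $\K$ be a class of $\sigma$-structures and $\F$ a class of $\tau$-structures with $\rk\K\leq\rk\F$. Let $k$ be as in Lemma~\ref{l:decompose}, and let $\rho,\Theta,\Pi$ be as above. If
\begin{equation}\label{eq:hypothesis}
\Pi(\Theta(A)\times T)\equiv_{\F}\Pi(\Theta(B)\times T)\quad\text{for all $\rho$-structures $T$},
\end{equation}
then $A\equiv_{\K}B$.
\end{proposition}
\begin{proof}
There is nothing to prove if $\rk\K=0$, so we may assume that $\F$ has a non-empty member $F$. The structure with $|F|$ elements and empty relations decomposes along $G_F$ into singleton bags. Lemma~\ref{l:transfer} gives $|A|^{|F|}=|B|^{|F|}$. Hence $A$ and $B$ have the same size $n$, and we may assume that $n>0$.

Let $C$ be a component of a member of $\K$. It has a $k$-decomposition along $G_{F'}$ for some $F'\in\F$. If $j$ of the bags are empty, add $j$ new elements to $C$, occurring in no relation, and put one in each of these bags. Lemma~\ref{l:transfer} now gives $n^j\hom(C,A)=n^j\hom(C,B)$. Cancelling $n^j$ and multiplying over components yields $A\equiv_{\K}B$.
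\end{proof}

\begin{remark}\label{r:loopless}
Suppose that $\F$ is a class of simple graphs. The structures $\Pi(X)$ are then symmetric, and we may delete their loops so that $\Pi$ always produces simple graphs. Lemma~\ref{l:transfer} and Proposition~\ref{p:transfer} remain valid, because the homomorphisms counted on the right-hand side of~\eqref{eq:transfer} are injective and so use no loops.
\end{remark}

\subsection{Proof of Theorem~\ref{t:general}}
We first show that if $\LL$ counts $\F$ and $\rk\K\leq\rk\F$, then $\LL$ counts $\K$. The two classes may have different signatures $\tau$ and $\sigma$. Let ${\approx}\in\LL[\tau]$ imply $\equiv_{\F}$, and take $\rho,\Theta,\Pi$ from Proposition~\ref{p:transfer}. Applying (I), (P) and (I) in turn, we find fragments $\approx_1,\approx_2,\approx_3$ such that, for all $A$, $B$ and $T$,
\begin{align*}
A\approx_3 B&\implies\Theta(A)\approx_2\Theta(B)\\
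&\implies\Theta(A)\times T\approx_1\Theta(B)\times T\\
&\implies\Pi(\Theta(A)\times T)\approx\Pi(\Theta(B)\times T).
\end{align*}
So $A\approx_3B$ implies~\eqref{eq:hypothesis}, and hence $A\equiv_{\K}B$.

Now let $R$ be the set of ranks of the classes that $\LL$ counts, over all signatures. It contains $0$, the rank of the empty class. We have shown that $\LL$ counts $\K$ if, and only if, $\rk\K$ is at most some element of $R$. If $R$ has a greatest element, let $\lambda$ be that element. Otherwise $R$ is an unbounded set of integers, so $\LL$ counts exactly the classes of integer rank, and we take $\lambda=\td$.
\qed

\begin{proof}[Proof of Theorem~\ref{t:main}\eqref{i:complete}]
We may assume that all fragments of $\LL$ have the form $\equiv_{\F}$. Then $\LL$ satisfies (P), and Theorem~\ref{t:general} provides $\lambda\in\Lambda$. Since $\LL$ counts every $\lambda$-bounded class, $\HH_\lambda\leq\LL$. If $\equiv_{\F}$ is a fragment of $\LL$, then $\LL$ counts $\F$, so $\F$ is $\lambda$-bounded. Hence $\LL\leq\HH_\lambda$.
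\end{proof}

\section{The Logics in the Classification}\label{s:list}

In this section we describe the logics $\HH_d$ syntactically and complete the proof of Theorem~\ref{t:main}.

\subsection{Counting tuples}
Consider the formulas built from atomic formulas, including equalities, by Boolean connectives and quantifiers $\exists_{\geq i}(y_1,\dots,y_j)$. Such a quantifier asserts that at least $i$ tuples of length $j$ satisfy the formula in its scope. Let $\CL_{d,k}$ consist of the formulas in which $1\leq j\leq k$ for every quantifier, and quantifiers are nested to depth at most $d$. Thus $\CL_{d,1}=\CL_d$.

The case $k=1$ of the next result is Grohe's theorem~\cite{Grohe20}. The proof uses linear combinations of labelled structures, in the manner of~\cite{Dvorak,FSS}.

\begin{theorem}\label{t:tuples}
Two $\sigma$-structures $A$ and $B$ satisfy the same sentences of $\CL_{d,k}$ if, and only if, $A\equiv_{\D_{d,k}}B$. Hence $\HH_d$ is equivalent to $(\CL_{d,k})_{k\geq 1}$.
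\end{theorem}

Fix $A$, $B$ and $k$, and let $X_n$ be the disjoint union of $A^n$ and $B^n$. In particular, $X_0$ has two points. For a structure $F$ and a tuple $\bar u\in F^n$, define $h_{F,\bar u}\colon X_n\to\mathbb R$ by letting $h_{F,\bar u}(\bar a)$ be the number of homomorphisms from $F$ to $A$, or to $B$, that send $\bar u$ to $\bar a$. Let $V^n_d$ be the linear span of the functions $h_{F,\bar u}$ with $G_F-\bar u\in\D_{d,k}$. Let $W^n_d$ be the linear span of the indicator functions of the $\CL_{d,k}$-formulas with free variables among $x_1,\dots,x_n$. Theorem~\ref{t:tuples} follows from the case $n=0$ of the next lemma.

\begin{lemma}\label{l:span}
$V^n_d=W^n_d$ for all $n,d\geq 0$.
\end{lemma}
\begin{proof}
Both spaces are unital algebras under pointwise multiplication. For $W^n_d$, use conjunction. For $V^n_d$, glue two structures along their distinguished tuples and note that $\D_{d,k}$ is closed under disjoint unions. Recall that a unital algebra of real functions on a finite set is determined by the pairs of points that it separates.

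We argue by induction on $d$. The functions $h_{F,\bar u}$ with $G_F-\bar u$ empty are exactly the indicator functions of conjunctions of atomic formulas. Hence $V^n_0=W^n_0$.

For the inductive step, let $\Sigma_j$ send a function on $X_{n+j}$ to the function on $X_n$ obtained by summing over the last $j$ coordinates. Let $E$ be the algebra generated by $V^n_0$ and the spaces $\Sigma_jV^{n+j}_d=\Sigma_jW^{n+j}_d$ for $1\leq j\leq k$. Two points of $X_n$ satisfy the same $\CL_{d+1,k}$-formulas precisely when they satisfy the same atomic formulas and, for each $j\leq k$ and each $\CL_{d,k}$-formula, have the same number of extensions by $j$ elements that satisfy it. So $W^n_{d+1}$ and $E$ separate the same points, and $W^n_{d+1}=E$.

If $\bar s\in F^j$, then $\Sigma_jh_{F,\bar u\bar s}=h_{F,\bar u}$. If moreover $j\leq k$ and $G_F-\bar u\bar s\in\D_{d,k}$, then $G_F-\bar u\in\D_{d+1,k}$. This shows that $E\subseteq V^n_{d+1}$. Conversely, suppose that $G_F-\bar u\in\D_{d+1,k}$. Then
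\[
h_{F,\bar u}=h_{F[\bar u],\bar u}\cdot\prod_K h_{F[K\cup\bar u],\bar u},
\]
where $K$ ranges over the components of $G_F-\bar u$. In each $K$, choose a tuple $\bar s$ of length $j$, with $1\leq j\leq k$, such that $K-\bar s\in\D_{d,k}$. The factor indexed by $K$ is $\Sigma_jh_{F[K\cup\bar u],\bar u\bar s}$, which lies in $E$. Hence $V^n_{d+1}=E$.
\end{proof}

\subsection{Closure under interpretations}

\begin{proposition}\label{p:closure}
Every $\HH_\lambda$ satisfies \textup{(I)}. If $\lambda\in\{0,\td,\pw,\tw,\infty\}$, then $\HH_\lambda$ is closed under first-order interpretations.
\end{proposition}
\begin{proof}
Let $\Gamma$ be an $m$-dimensional interpretation, and let $F$ range over a $\lambda$-bounded class. Introduce $m$ variables for each element of $F$, and identify the variables with the vertices of $G_F\boxtimes K_m$. Then $\hom(F,\Gamma(A))$ is the sum, over all assignments of the variables in $A$, of a product of indicator functions. There is one factor for each element of $F$, given by the domain formula, and one for each tuple in a relation of $F$. The variables of each factor form a clique of $G_F\boxtimes K_m$.

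The indicator function of a quantifier-free formula is a polynomial in those of its atomic subformulas. Expanding the product therefore expresses $\hom(F,\Gamma(-))$ as a linear combination of numbers of solutions to conjunctions of atomic formulas. Each such number is $\hom(F',-)$, where $F'$ is obtained by identifying variables along the equalities and taking the other atomic formulas as tuples. The graph $G_{F'}$ is a minor of $G_F\boxtimes K_m$. By Lemma~\ref{l:robust}, the structures $F'$ form a $\lambda$-bounded class, which proves (I).

The second claim is clear for $\lambda=0$ and $\lambda=\infty$. For the remaining cases, let $\Gamma$ be a first-order interpretation of quantifier depth at most $q$, and fix $A$ and $B$. By Lemma~\ref{l:span} with $k=1$, each factor above agrees on $A$ and $B$ with a linear combination of functions $h_{K,\bar u}$ such that $G_K-\bar u$ has tree-depth at most $q$. Expanding again, we express $\hom(F,\Gamma(A))$ and $\hom(F,\Gamma(B))$ by one and the same linear combination of counts $\hom(F',-)$. Now $G_{F'}$ is a minor of a graph obtained from $G_F\boxtimes K_m$ by adding disjoint graphs of tree-depth at most $q$, each joined only to a clique of $G_F\boxtimes K_m$.

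Such additions increase tree-depth, path-width and tree-width by at most $q$ in total. For tree-depth, a clique lies on one branch of an elimination forest, and the new graph can be placed below it. For the other two measures, take a bag containing the clique, and add it to all bags of a path decomposition of the new graph with bags of size at most $q$. Then insert the resulting path next to the original bag. So the structures $F'$ lie in a $\lambda$-bounded class that does not depend on $A$ and $B$.
\end{proof}

\subsection{Strictness}
By a \emph{digraph} we mean a structure with one binary relation. For a digraph $A$, let $A^\circ$ be the substructure induced by the vertices with an outgoing edge. The operation $A\mapsto A^\circ$ is a first-order interpretation.

\begin{lemma}\label{l:cones}
For all $d,k\geq 1$ there are digraphs $A_d$ and $B_d$ such that
\[
A_d\equiv_{\D_{d,k}}B_d\qquad\text{and}\qquad A_d^\circ\not\equiv_{\D_{d,1}}B_d^\circ .
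\]
\end{lemma}
\begin{proof}
Put $m\coloneqq k+1$. Let $\cone(X)$ be the digraph $X$ together with a new vertex, the \emph{apex}, and an edge from the apex to every vertex of $X$. Let $A_0$ be a single vertex without a loop, and let $B_0$ be empty. Given $A_d$ and $B_d$, put $Z_j\coloneqq\cone(jA_d+(m-j)B_d)$ for $0\leq j\leq m$, and define the disjoint unions
\[
A_{d+1}\coloneqq\sum_{j\text{ even}}\binom mj Z_j,
\qquad
B_{d+1}\coloneqq\sum_{j\text{ odd}}\binom mj Z_j .
\]
We use the fact that, for a polynomial $p$ of degree at most $m$, the sum $\sum_j(-1)^j\binom mj p(j)$ equals $(-1)^m m!$ times the coefficient of $j^m$ in $p$.

We first show that $A_d\equiv_{\D_{d,k}}B_d$ for all $d\geq 0$. This is trivial for $d=0$. Let $K\in\D_{d+1,k}$ be a connected digraph, and choose $S$ with $|S|\leq k$ and $K-S\in\D_{d,k}$. Sorting homomorphisms by the preimage $U$ of the apex gives
\[
\hom(K,Z_j)=\sum_U\ \prod_{K'}\bigl(j\hom(K',A_d)+(m-j)\hom(K',B_d)\bigr).
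\]
Here $U$ ranges over the sets of vertices of $K$ that have no incoming edges, and $K'$ over the components of $K-U$. If $K'$ avoids $S$, then $K'\in\D_{d,k}$, and by induction its factor does not depend on $j$. At most $k$ components meet $S$. So $\hom(K,Z_j)$ is a polynomial in $j$ of degree less than $m$, and $\hom(K,A_{d+1})=\hom(K,B_{d+1})$.

Let $\vec Y_d$ be the tree $Y_{d,m}$ directed away from its root. Since $\vec Y_{d-1}\in\D_{d,1}$, it suffices to show for $d\geq 1$ that the numbers
\[
a_d\coloneqq\hom(\vec Y_{d-1},A_d^\circ)\qquad\text{and}\qquad b_d\coloneqq\hom(\vec Y_{d-1},B_d^\circ)
\]
differ. In the construction of $A_1$ and $B_1$, the digraph $Z_j^\circ$ is empty for $j=0$ and is a single vertex otherwise. Hence $a_1-b_1=\sum_{j\geq 1}(-1)^j\binom mj=-1$.

For $d\geq 1$ both $A_d$ and $B_d$ are non-empty, so in the construction of $A_{d+1}$ and $B_{d+1}$ we have $Z_j^\circ=\cone(jA_d^\circ+(m-j)B_d^\circ)$. Directed walks in $A_d$ and $B_d$ have at most $d+1$ vertices, so those in $A_d^\circ$ and $B_d^\circ$ have at most $d$. A branch of $\vec Y_d$ has $d+1$ vertices, so every homomorphism $\vec Y_d\to Z_j^\circ$ uses the apex. The apex has no incoming edges, so its preimage is exactly the root. Therefore
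\[
\hom(\vec Y_d,Z_j^\circ)=\bigl(ja_d+(m-j)b_d\bigr)^m,
\]
and $a_{d+1}-b_{d+1}=(-1)^m m!\,(a_d-b_d)^m\neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}\eqref{i:sound} and \eqref{i:fo}]
Proposition~\ref{p:closure} gives the closure properties. By Lemma~\ref{l:cones}, for $d\geq 1$ no fragment of $\HH_d$ guarantees that $A^\circ\equiv_{\D_{d,1}}B^\circ$. So $\HH_d$ is not closed under first-order interpretations, and item~\ref{i:fo} follows.

Clearly $\lambda\leq\mu$ implies $\HH_\lambda\leq\HH_\mu$. It remains to see that the chain is strict.

The logic $\HH_1$ determines the size of a structure and $\HH_0$ does not. For $d\geq 1$, take the digraphs of Lemma~\ref{l:cones}. By Theorem~\ref{t:tuples}, a sentence of $\CL_d$ distinguishes $A_d^\circ$ from $B_d^\circ$. Relativising its quantifiers to the vertices with an outgoing edge gives a sentence of $\CL_{d+1}$ that distinguishes $A_d$ from $B_d$. As $k$ is arbitrary, no fragment of $\HH_d$ implies $\equiv_{\D_{d+1,1}}$. Hence $\HH_{d+1}\not\leq\HH_d$, and so also $\HH_{\td}\not\leq\HH_d$.

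Next, let $C_n$ be the undirected cycle of length $n$. Given a class $\F$ of digraphs of bounded tree-depth, choose an odd $\ell\geq 3$ exceeding the length of every cycle in its Gaifman graphs. Let $K$ be a component of a member of $\F$, and let $n\geq\ell$. No cycle of $G_K$ can wind around $C_n$, so every homomorphism $K\to C_n$ lifts to the two-way infinite path. Thus $\hom(K,C_n)=n\,c_K$ with $c_K$ independent of $n$, and $C_\ell+C_\ell\equiv_{\F}C_{2\ell}$. However, $C_\ell$ has path-width $2$ and maps to the first of these graphs but not to the second. Hence $\HH_{\pw}\not\leq\HH_{\td}$.

For every $k$ and every simple graph $F$ of path-width greater than $k$, there are two simple graphs with the same counts from all simple graphs of path-width at most $k$ but different counts from $F$; see~\cite{SeppeltThesis} or~\cite[Theorem~4.13]{Schindling}. They also have the same counts from all digraphs $K$ of path-width at most $k$, because the count from $K$ into a simple graph is zero if $K$ has a loop, and equals the count from $G_K$ otherwise. Trees have unbounded path-width, so $\HH_{\tw}\not\leq\HH_{\pw}$.

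Finally, for every $k$ there are non-isomorphic graphs that are equivalent in $\CL^k$~\cite{CFI}. Hence $\HH_\infty\not\leq\HH_{\tw}$.
\end{proof}

\section{Applications to Finite Model Theory}\label{s:applications}

\subsection{Lindstr\"om-type theorems}
Three familiar relations on simple graphs mark the last three steps of the chain. Co-spectrality is characterised by the counts from cycles together with the numbers of vertices and edges. Fractional isomorphism is characterised by the counts from trees~\cite{Dvorak,DGR}. Quantum isomorphism is characterised by the counts from planar graphs~\cite{MR}.

\begin{corollary}\label{c:thresholds}
Let $\LL$ satisfy \textup{(I)} and \textup{(P)}.
\begin{enumerate}
\item If a fragment of $\LL$ implies co-spectrality of simple graphs, then $\HH_{\pw}\leq\LL$.
\item If a fragment of $\LL$ implies fractional isomorphism of simple graphs, then $\HH_{\tw}\leq\LL$.
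\item If a fragment of $\LL$ implies quantum isomorphism of simple graphs, then in every signature isomorphism is a fragment of $\LL$.
\end{enumerate}
\end{corollary}
\begin{proof}
The classes of cycles, trees and planar graphs have ranks $\pw$, $\tw$ and $\infty$. By Remark~\ref{r:loopless}, the first paragraph of the proof of Theorem~\ref{t:general} applies to a class $\F$ of simple graphs even if $\approx$ implies $\equiv_{\F}$ only on simple graphs.
\end{proof}

\begin{corollary}\label{c:lindstrom}
Among the logics that satisfy \textup{(I)} and have a Lov\'asz-type theorem:
\begin{enumerate}
\item $(\CL_n)_n$ is the greatest in which no fragment implies co-spectrality;
\item $\HH_{\pw}$ is the greatest in which no fragment implies fractional isomorphism;
\item $(\CL^k)_k$ is the greatest in which no fragment implies isomorphism of simple graphs.
\end{enumerate}
\end{corollary}
\begin{proof}
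By Corollary~\ref{c:thresholds} and the strictness of the chain, $\HH_{\td}$, $\HH_{\pw}$ and $\HH_{\tw}$ have the respective properties. In each case the next logic in the chain does not. Now apply Theorem~\ref{t:main}.
\end{proof}

\subsection{Generalised quantifiers}
Theorem~\ref{t:main} concerns all fragments of a logic at once. For the step from counting logic to isomorphism, it is enough that a single fragment be characterised by homomorphism counts.

\begin{theorem}\label{t:single}
For every signature $\sigma$ there is a signature $\rho$, with only unary and binary symbols, such that the following holds. Let $\LL$ satisfy \textup{(I)}, and let ${\approx}\in\LL[\rho]$ be preserved by the one-dimensional interpretations from $\rho$ to $\rho$. If $\approx$ coincides with $\equiv_{\F}$ for some class $\F$, then either $\approx$ is implied by equivalence in some $\CL^w$, or isomorphism belongs to $\LL[\sigma]$.
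\end{theorem}
\begin{proof}
Let $k$ be the number that Lemma~\ref{l:decompose} associates with $\sigma$ in the case of rank $\infty$. Let $\rho$ be the signature of Section~\ref{s:transfer} for $\sigma$ and $k$, and define $\Theta$ and $\Pi$ with $\tau\coloneqq\rho$. This is not circular, since $\rho$ does not depend on $\tau$.

If $\F$ has bounded tree-width, the first alternative holds. Otherwise $\rk\F=\infty$. By (I), choose ${\approx'}\in\LL[\sigma]$ such that $A\approx'B$ implies $\Theta(A)\equiv_{\F}\Theta(B)$. The relation $\equiv_{\F}$ is preserved by products and, by assumption, by $\Pi$. So $A\approx'B$ implies~\eqref{eq:hypothesis}. Proposition~\ref{p:transfer}, applied to the class $\K$ of all $\sigma$-structures, and Lov\'asz's theorem now give $A\cong B$.
\end{proof}

Let $Q$ be any family of Lindstr\"om quantifiers, that is, of isomorphism-closed classes of structures. Let $\FO(Q)$ extend first-order logic by their \emph{vectorisations}. These assert that a structure defined on tuples of any fixed length, by a domain formula and formulas for the relations, belongs to a given class in $Q$. Substituting an $m$-dimensional interpretation into a $k$-variable sentence of $\FO(Q)$ gives a sentence with $km$ variables. So the $k$-variable fragments $\FO^k(Q)$ form a logic satisfying (I), and each is preserved by one-dimensional interpretations. Theorem~\ref{t:single}, with $\sigma$ the signature of graphs, yields the following.

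\begin{corollary}\label{c:quantifiers}
There is a signature $\rho$ such that the following holds for every family $Q$ for which no $\FO^k(Q)$ distinguishes all non-isomorphic graphs. If, for some $k$, equivalence of $\rho$-structures in $\FO^k(Q)$ is characterised by homomorphism counts, then it is implied by equivalence in some $\CL^w$.
\end{corollary}

The hypothesis holds for the linear-algebraic quantifiers over all prime fields~\cite{DGL}, which are those studied in~\cite{LPS}. Corollary~\ref{c:quantifiers} shows that the obstruction is not specific to linear algebra.

\subsection{Game comonads}
We recall the setting of~\cite{DJR}. Let $\sigma^+$ extend $\sigma$ by a binary symbol, let $J$ be the functor that interprets this symbol as equality, and let $H$ be its left adjoint~\cite[Lemma~25]{DJR}. For a comonad $\CC$ on the category of all $\sigma^+$-structures, finite or not, write $A\approx_{\CC}B$ if the cofree coalgebras on $J(A)$ and $J(B)$ are isomorphic. Call a relation \emph{comonadic} if it is an intersection of relations $\approx_{\CC}$, where each $\CC$ sends finite structures to finite structures. This covers the relations to which~\cite[Theorem~16]{DJR} applies, as well as equivalence in $\CL^k$.

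\begin{corollary}\label{c:comonads}
If a logic satisfies \textup{(I)} and all of its fragments are comonadic, then it is equivalent to some $\HH_\lambda$.
\end{corollary}
\begin{proof}
Suppose that $\CC$ preserves finiteness. By~\cite[Corollary~14]{DJR}, two finite $\CC$-coalgebras are isomorphic precisely when they receive equally many morphisms from every finite coalgebra. If such a coalgebra has carrier $D$, then by the two adjunctions the number of morphisms from it to the cofree coalgebra on $J(A)$ is $\hom(H(D),A)$. So $\approx_{\CC}$ has the form $\equiv_{\F}$. The same is true of any intersection of such relations, and Theorem~\ref{t:main} applies.
\end{proof}

The concluding section of~\cite{DJR} asks about comonads for co-spectrality and quantum isomorphism. Corollaries~\ref{c:thresholds} and~\ref{c:comonads} describe what happens when these relations are placed in a comonadic logic satisfying (I). The first brings with it all of $\HH_{\pw}$, and the second brings isomorphism.

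\section{Logics on Simple Graphs}\label{s:graphs}

Homomorphism counts are often studied on simple graphs only, whereas the proof of Theorem~\ref{t:main} passes through an auxiliary signature. We show here that the classification does not depend on this. Throughout the section, all graphs are simple.

\begin{theorem}\label{t:graphs}
Let $\LL$ be a non-empty set of relations on graphs, each of the form $\equiv_{\F}$ for a class $\F$ of graphs. Suppose that \textup{(I)} holds for the interpretations that send graphs to graphs. Then there is $\lambda\in\Lambda$ such that $\LL$ counts exactly the $\lambda$-bounded classes of graphs. In particular, $\LL$ is equivalent to the restriction of $\HH_\lambda$ to graphs.
\end{theorem}

We use a lemma of Seppelt~\cite{Seppelt}, whose proof goes back to~\cite{CDM}. Suppose that $\equiv_{\F}$ determines the value of a finite linear combination $\sum_i\alpha_i\hom(K_i,-)$, where the graphs $K_i$ are pairwise non-isomorphic and all $\alpha_i$ are non-zero. Then $\equiv_{\F}$ determines each $\hom(K_i,-)$. The second step below is also taken from~\cite{Seppelt}.

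\begin{proof}
Let $\LL$ count a class $\F$ with a non-empty member. We show that it counts three derived classes.

\emph{Blow-ups.} Let $\Gamma(A)$ have as vertices the ordered $k$-cliques of $A$, two being adjacent if together they form a $2k$-clique. Then $\hom(F,\Gamma(A))=\hom(F\boxtimes K_k,A)$. So $\LL$ counts $\{F\boxtimes K_k\mid F\in\F\}$ for each $k$.

\emph{Spanning subgraphs.} In the complement $\overline A$, the indicator function of adjacency is $1-[a\sim a']-[a=a']$, where $\sim$ is adjacency in $A$. Expand $\hom(F,\overline A)$ accordingly. The terms that use no equality are $(-1)^{|E(F')|}\hom(F',A)$, for the spanning subgraphs $F'$ of $F$. Every other term vanishes or counts homomorphisms from a graph with fewer vertices. Isomorphic spanning subgraphs have the same sign, so none of them cancels. By the lemma, $\LL$ counts the class $\F'$ of all spanning subgraphs of members of $\F$.

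\emph{Connected minors.} Let $\Gamma(A)$ be the graph on $A^2$ in which $(a,b)$ and $(a',b')$ are adjacent if $b\neq b'$ and $a,a'$ are equal or adjacent. Then
\[
\hom(F',\Gamma(A))=\chi_{F'}(|A|)\sum_{D\subseteq E(F')}\hom(F'/D,A).
\]
Here $\chi_{F'}$ is the chromatic polynomial, $F'/D$ is obtained by contracting $D$, and a term is omitted if an edge outside $D$ becomes a loop. Choose a relation in $\LL$ that determines the left-hand side for all $F'\in\F'$. It determines $|A|$, because $\F'$ contains a non-empty graph without edges.

Let $M$ be a connected minor, with at least one edge, of a member of $\F$. Then, for some $F'\in\F'$ and some $D$, the graph $F'/D$ consists of $M$ and isolated vertices. Since $|A|=\hom(K_1,A)$, the right-hand side above is a linear combination of homomorphism counts. As $\chi_{F'}$ is monic, $M+jK_1$ has a positive coefficient for the largest $j$ that occurs in the expansion. By the lemma, our relation determines $|A|^j\hom(M,A)$, and hence $\hom(M,A)$. So $\LL$ counts the class of all connected minors of members of $\F$.

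Now suppose that $\rk\K\leq\rk\F$. By Lemma~\ref{l:decompose}, there is $k$ such that every component $C$ of a member of $\K$ has a $k$-decomposition along some $F\in\F$. Assigning to the elements of each bag distinct vertices of the corresponding clique exhibits $C$ as a minor of $F\boxtimes K_k$. So $\LL$ counts $\K$. The proof is completed as for Theorem~\ref{t:general} and Theorem~\ref{t:main}\eqref{i:complete}.
\end{proof}

\section{Conclusion}

We have determined the logics that are closed under interpretations and have a Lov\'asz-type theorem. The result explains why tree-depth, path-width and tree-width keep reappearing in this subject: for logics closed under first-order reductions, they are the only possibilities between the trivial logic and isomorphism. It also shows where new theorems can still be found. They must either grade one of the logics $\HH_\lambda$ in a different way, as the fragments $\CL^k\cap\CL_n$ of~\cite{DJR} do, or concern a logic that is not closed under interpretations, such as graded modal logic.

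Our classification compares families of relations, and does not say when two individual classes give the same relation. That finer question has a more complicated answer. Counts from a proper minor-closed class never determine all graphs~\cite{KMNRSY}, but distinct classes closed under minors and disjoint unions can give the same relation~\cite{Kristjansson}. Between the two questions lies the problem of classifying the logics that are closed only under one-dimensional interpretations with parameters. Blow-ups are no longer available there, and we expect the answer to involve the surfaces and vortices of the graph minor structure theorem.

\end{document}
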